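# Korn inequalities on Lipschitz domains: a complete algebraic classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all constant coefficient operators $A$, homogeneous in the sense of Douglis and Nirenberg, for which $Au$ controls the Sobolev distance from $u$ to $\ker A$ on every bounded Lipschitz domain. We treat free, Dirichlet and mixed boundary conditions, and the kernel may be infinite-dimensional. The three cases have three different answers, all read off from one factorization of the minors of the symbol. We also prove a Poincaré lemma with optimal regularity, answer a question of Irving, Li and Raiţă, and obtain endpoint Korn–Maxwell–Sobolev inequalities with partial boundary conditions.

## 1. Introduction

Bauer, Neff, Pauly and Starke [BNPS] proved inequalities such as
$$\|T\|_{L^2}\le C\big(\|\operatorname{dev}\operatorname{sym}T\|_{L^2}+\|\operatorname{dev}\operatorname{Curl}T\|_{L^2}\big)$$
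under a boundary condition on part of $\partial\Omega$. They asked which other combinations work, and found two obstructions. First, the kernel can be infinite-dimensional. Second, the planar trace-free Korn inequality holds under a full Dirichlet condition but fails under a partial one, although the kernel is then trivial.

We answer the general question behind these examples: *which operators control the distance to their kernel on domains, and under which boundary conditions?*

### 1.1 Setting

Throughout, $n\ge2$, $D=-i\nabla$, and $1<p<\infty$ unless stated otherwise. Functions and coefficients are complex and $u\cdot v$ is bilinear. Real operators are included by complexification.

A *Lipschitz pair* $(\Omega,\Gamma)$ consists of a bounded connected open set $\Omega\subset\mathbb R^n$ and a relatively open set $\Gamma\subset\partial\Omega$ with the following property. Near each boundary point, in suitable orthonormal coordinates, $\Omega=\{x_n>\gamma(x_1,\dots,x_{n-1})\}$, and $\Gamma$ is empty, the whole boundary, or $\partial\Omega\cap\{x_1>\kappa(x_2,\dots,x_{n-1})\}$. Here $\gamma$ and $\kappa$ are Lipschitz. Put $\Gamma'=\partial\Omega\setminus\overline\Gamma$.

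Let $\mathcal D_\Gamma$ be the space of restrictions to $\Omega$ of functions in $C_c^\infty(\mathbb R^n\setminus\overline\Gamma)$. For integers $s\ge0$, let $W^{s,p}_\Gamma$ be its closure in $W^{s,p}(\Omega)$. For $s<0$, put $W_\Gamma^{s,p}=(W_{\Gamma'}^{-s,p'})^*$. When $\Gamma=\emptyset$ these are the usual spaces $W^{s,p}(\Omega)$.

Integration by parts between $\mathcal D_\Gamma$ and $\mathcal D_{\Gamma'}$ produces no boundary terms. For every $s\in\mathbb Z$, the space $\mathcal D_\Gamma$ is dense in $W_\Gamma^{s,p}$, derivatives are bounded $W_\Gamma^{s+1,p}\to W_\Gamma^{s,p}$, and the inclusion between these two spaces is compact. For $a\in\mathbb Z^N$ write $W_\Gamma^{a,p}=\prod_jW_\Gamma^{a_j,p}$, with norm $\|\cdot\|_{a,p}$.

An $M\times N$ polynomial matrix $A(\xi)$ has *type* $(a,b)$ if each $A_{ij}$ is zero or homogeneous of degree $a_j-b_i$. We write $A$ also for $A(D)$. The inequality we study is
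$$\inf\{\|u-v\|_{a,p}:\ v\in W_\Gamma^{a,p},\ Av=0\}\le C\|Au\|_{b,p}\qquad(u\in W_\Gamma^{a,p}).\tag{K}$$
For a homogeneous operator of order $k$, the weights $a_j=k$, $b_i=0$ give Korn's inequality. The weights $a_j=0$, $b_i=-k$ give the Fonseca–Müller estimate on a domain. Unequal weights cover incompatible fields.

We say that $A$ has *real*, respectively *complex*, *constant rank* if $\operatorname{rank}A(\xi)$ is constant on $\mathbb R^n\setminus0$, respectively on $\mathbb C^n\setminus0$.

### 1.2 Previous results

On $\mathbb R^n$, the analogue of (K) is equivalent to real constant rank (Fonseca–Müller [FM], Guerra–Raiţă [GuR]). On domains, the main known results concern special classes.

- Smith [Sm] proved (K) for $\mathbb C$-*elliptic* operators, those whose symbol is injective on $\mathbb C^n\setminus0$. Their kernels are finite-dimensional.
- Arroyo-Rabasa [AR] proved it for $\Gamma=\emptyset$ when $\operatorname{im}A(\xi)$ is independent of real $\xi\neq0$. He asked whether real constant rank suffices.
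- It holds for the de Rham complex (Costabel–McIntosh [CM]) and for complexes derived from it by the BGG construction (Arnold–Hu [AH]). Pauly and Schomburg [PS] treat particular complexes with mixed conditions.
- For complex constant rank, Gmeineder and Schiffer [GS1] proved a Poincaré lemma when $n=2$. Schiffer [Sc] determined which differential expressions are controlled by $Au$.
- Sweeney [Sw] studied $L^2$ coercivity for first order elliptic complexes on smooth domains. Its failure for the $\bar\partial$-Neumann problem is classical.

In 2026, Irving, Li and Raiţă [ILR] posed as an outstanding open problem whether every homogeneous operator of order $k$ and real constant rank satisfies, on the unit ball $\mathbb B$,
$$\inf_{\pi\in\mathcal D'(\mathbb B),\ A\pi=0}\|\nabla^j(u-\pi)\|_{L^p(\mathbb B)}\le C\|Au\|_{L^p(\mathbb B)}\qquad(u\in C^\infty(\overline{\mathbb B})),\tag{P}$$
for $1\le j<k$ and $1\le p\le\infty$. They also list $j=k$ as open, even for elliptic operators.

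Korn–Maxwell–Sobolev inequalities for general incompatibilities were studied in [GLN] for $p>1$. The endpoint $p=1$ was proved in [GLV] on $\mathbb R^n$ and for full Dirichlet conditions. For endpoint results on domains with the operator Curl, see [CG, GS2].

### 1.3 New results

Let $A\ne0$ have generic rank $r$, and let $\mu_{IJ}$ be its $r\times r$ minor with rows $I$ and columns $J$. The matrix $(\mu_{IJ})$ has rank one over $\mathbb C(\xi)$. By Gauss's lemma,
$$\boxed{\ \mu_{IJ}(\xi)=g(\xi)\,\alpha_I(\xi)\,\beta_J(\xi)\ }$$
where $g$ is the greatest common divisor of the minors, and each of the polynomial vectors $\alpha,\beta$ has entries without a common factor. The factors are unique up to constants, and their entries are homogeneous. Where $A(\zeta)$ has rank $r$, the vectors $\alpha(\zeta)\in\Lambda^r\mathbb C^M$ and $\beta(\zeta)$ are Plücker vectors of its column space and row space.

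Real constant rank means that $g,\alpha,\beta$ have no zeros in $\mathbb R^n\setminus0$. Complex constant rank means that they have none in $\mathbb C^n\setminus0$, which forces $g$ to be constant.

**Theorem A (classification).** *Let $A\ne0$ have type $(a,b)$. Fix a row of the table.*

| Boundary condition | Algebraic condition | Test set in $\partial\mathbb B$ |
|---|---|---|
| free: $\Gamma=\emptyset$ | (Fr): real constant rank, and $\alpha\ne0$ on $\mathbb C^n\setminus0$ | $\emptyset$ |
| Dirichlet: $\Gamma=\partial\Omega$ | (Di): real constant rank, and $\beta\ne0$ on $\mathbb C^n\setminus0$ | $\partial\mathbb B$ |
| mixed: $\Gamma,\Gamma'\ne\emptyset$ | (Mx): complex constant rank | an open hemisphere |

*The following are equivalent.*

1. *$A$ satisfies the algebraic condition.*
2. *For every Lipschitz pair of this kind and every $p$, there is a bounded linear map $T:W_\Gamma^{b,p}\to W_\Gamma^{a,p}$ with $ATA=A$. In particular, (K) holds with $v=u-TAu$.*
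3. *For one $p$, (K) holds on $\mathbb B$ with $\Gamma$ the test set.*

*In the first two rows, $\mathbb B$ may be replaced by any bounded $C^1$ domain. If $g$ is not constant, (K) fails for every mixed Lipschitz pair.*

Here are some examples, with entries given up to signs and order.

| Operator | $g$ | $\alpha$ | $\beta$ | Conditions satisfied |
|---|---|---|---|---|
| curl, $n=3$ | $1$ | $\xi$ | $\xi$ | all three |
| $\operatorname{dev}\operatorname{sym}\nabla$, $n=2$ | $\xi\cdot\xi$ | $1$ | $1$ | (Fr), (Di) |
| (div, curl), $n=3$ | $\xi\cdot\xi$ | $(\xi,0)$ | $1$ | (Fr), (Di) |
| $u\mapsto(\partial_1u+i\partial_2u,\partial_3u)$ | $1$ | $(\xi_1+i\xi_2,\xi_3)$ | $1$ | (Di) |
| its transpose | $1$ | $1$ | $(\xi_1+i\xi_2,\xi_3)$ | (Fr) |

The second line explains the counterexample in [BNPS].

**Theorem B (Poincaré lemma).** *Let $A,B$ have types $(a,b)$ and $(b,c)$, with $BA=0$ and $\operatorname{rank}B(\zeta)=M-r$ on $\mathbb C^n\setminus0$. Assume that $A$ has complex constant rank, or that $A$ has real constant rank and $\Gamma=\emptyset$. Put $Y=\{f\in W_\Gamma^{b,p}:Bf=0\}$.*

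1. *$AW_\Gamma^{a,p}$ is closed and has finite codimension in $Y$, and $A$ has a bounded linear right inverse on it.*
2. *If $\Gamma=\emptyset$ and $\Omega$ is contractible, each $f\in Y$ equals $Au$ plus a polynomial, with $u\in W^{a,p}(\Omega)$. The polynomial can be omitted if the rows of $B$ generate all polynomial relations among the rows of $A$.*
3. *If $\Gamma=\emptyset$, $u\in W^{a-t,p}(\Omega)$ for some integer $t\ge0$, and $Au\in W^{b,p}(\Omega)$, then $Au\in AW^{a,p}(\Omega)$.*

In particular, part 1 applies with arbitrary $\Gamma$ to every complex whose symbol sequence is exact on $\mathbb C^n\setminus0$.

**Theorem C (the problem of Irving, Li and Raiţă).**

1. *Let $A$ be homogeneous of order $k\ge1$ and satisfy (Fr). When $n=2$, real constant rank implies (Fr). On every bounded Lipschitz domain, (P) holds for $0\le j<k$ and $1\le p\le\infty$. For $1<p<\infty$, each $u\in L^p$ with $Au\in L^p$ admits $v\in L^p$ with $Av=0$ and $\|u-v\|_{W^{k,p}}\le C\|Au\|_{L^p}$.*
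2. *For every $n\ge3$ and $k\ge1$, there are a real homogeneous elliptic operator $A$ of order $k$ and polynomial fields $u^\lambda$ such that, for every $j\ge0$,*
$$\frac{\inf_{A\pi=0}\|\nabla^j(u^\lambda-\pi)\|_{L^1(\mathbb B)}}{\|Au^\lambda\|_{L^\infty(\mathbb B)}}\longrightarrow\infty .$$

Thus the answer is yes in the plane and no in every higher dimension.

**Theorem D (incompatible fields).** *Let $\Pi$ be a constant matrix and let $A$ be homogeneous of order $k\ge1$. Suppose that the restriction $A_0\neq0$ of $A$ to $\ker\Pi$-valued fields satisfies the condition of Theorem A corresponding to $\Gamma$. Put $\mathcal K=\{v\in W_\Gamma^{k-1,q}:\Pi v=0,\ Av=0\}$. For $1<q<\infty$ and $u\in\mathcal D_\Gamma^N$,*
$$\operatorname{dist}_{W^{k-1,q}}(u,\mathcal K)\le C\big(\|\Pi u\|_{W^{k-1,q}}+\|Au\|_{W_\Gamma^{-1,q}}\big).\tag{1}$$
*For $1\le p<n$ and $q=np/(n-p)$, the last norm may be replaced by $\|Au\|_{L^p}$. When $p=1$ we assume for this that $A_0$ is canceling, meaning $\bigcap_{\xi\in\mathbb R^n\setminus0}\operatorname{im}A_0(\xi)=0$.*

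*If $A_0$ is $\mathbb C$-elliptic, all these hypotheses hold, and $\mathcal K=0$ whenever $\Gamma\ne\emptyset$.*

Theorem D contains the Dev–Div, DevSym–Curl and DevSym–DevCurl inequalities of [BNPS]. Here are two further cases with $n=3$ and $\Pi=\operatorname{sym}$. On skew-symmetric fields, Div acts as curl on the axial vector, up to sign. So the Sym–Div inequality, disproved in [BNPS], holds modulo its kernel. Likewise $\operatorname{dev}\operatorname{sym}\operatorname{Curl}$ acts as the $\mathbb C$-elliptic operator $\operatorname{dev}\operatorname{sym}\nabla$. Hence
$$\|T\|_{L^{3/2}}\le C\big(\|\operatorname{sym}T\|_{L^{3/2}}+\|\operatorname{dev}\operatorname{sym}\operatorname{Curl}T\|_{L^1}\big)$$
for smooth $T$ vanishing near any nonempty $\Gamma$. In [GLV] this was obtained for $\Gamma=\partial\Omega$.

We do not claim that the conditions of Theorem A are necessary on each individual Lipschitz pair, or that (Fr) is necessary for (P) with $j<k$.

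**Method.** For sufficiency, we transfer one estimate for the de Rham complex to all admissible operators. Such transfer is the idea behind [AH]. Here it is carried out by a vanishing lemma for Tor, applied to bounded operators modulo compact ones. The module viewpoint goes back to Malgrange and Palamodov; see [HNR] for its relation to constant rank, and [ARS] for annihilators built from exterior products. For necessity, we show that (K) forces the planes $\operatorname{im}A(\zeta)$ to have limits at complex frequencies.

## 2. An estimate for the de Rham complex

In this section we omit $p$ from the notation.

**Lemma 1.** *For each Lipschitz pair there is a linear operator $V$ on differential forms, lowering the degree by one and bounded $W_\Gamma^s\to W_\Gamma^{s+1}$ for all $s\in\mathbb Z$, such that*
$$\|u-dVu\|_s\le C_s\big(\|du\|_{s-1}+\|u\|_{s-1}\big)\qquad(u\in W^s_\Gamma).\tag{2}$$

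*Proof.* An *epigraph* is the open set above a Lipschitz graph, in some orthonormal coordinates. On an epigraph, Rychkov's operator [Ry] extends $W^{s,p}$ boundedly to $\mathbb R^n$ for all $s$ simultaneously.

**Step 1: epigraphs.** We use a convolution version of the operators in [CM]. Let $O$ be an epigraph or $\mathbb R^n$. Choose an open convex cone $\mathcal C$ with $O+\mathcal C\subset O$, and $\rho\in C_c^\infty(-\mathcal C)$ with $\int\rho=1$. Put
$$k_l(x)=\int_0^1t^{-n}(x_l\rho)(x/t)\,dt .$$
Differentiating $t^{-n}\rho(x/t)$ in $t$ gives $\sum_l\partial_lk_l=\delta_0-\rho$. Moreover,
$$|\partial^\sigma\widehat{k_l}(\xi)|\le C\int_0^1t^{|\sigma|}(1+t|\xi|)^{-|\sigma|-2}dt\le C(1+|\xi|)^{-1-|\sigma|}.$$
By Mikhlin's theorem, convolution with $k_l$ gains one derivative. Because of their supports, convolution with $k_l$ and with $\rho$ is defined on distributions on $O$. Hence $h_Ou=\sum_lk_l*(e_l\lrcorner u)$ maps $W^s(O)$ to $W^{s+1}(O)$, and $dh_O+h_Od=I-\rho*$. So $h_O$ satisfies (2) in the spaces $W^s(O)$.

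**Step 2: local models.** Near a point of $\overline\Omega$, the pair agrees with an unbounded model pair $(\Omega_0,\Gamma_0)$. To each model we assign open sets $G\subset O$ with $O=\Omega_0\cup\Gamma_0\cup G$:

- interior or free model: $O=\Omega_0$ and $G=\emptyset$;
- Dirichlet model: $O=\mathbb R^n$ and $G=\{x_n<\gamma\}$;
- mixed model: $O=\{x_n>\gamma\}\cup\{x_1>\kappa\}$ and $G=\{x_n<\gamma\}\cap\{x_1>\kappa\}$.

In the mixed model, $O$ and $G$ are epigraphs. Indeed, for $\lambda>\operatorname{Lip}\gamma$, both $x_1-\kappa$ and $\pm(x_n-\gamma)$ increase at a uniform positive rate in all directions near $e_1\pm\lambda e_n$. The corresponding sets for $(\Omega_0,\Gamma_0')$ are $O'=\mathbb R^n\setminus\overline G$ and $G'=\mathbb R^n\setminus\overline O$.

We claim that extension by zero, defined first on $\mathcal D_{\Gamma_0}$, gives an isomorphism
$$W^s_{\Gamma_0}\cong\{u\in W^s(O):u|_G=0\}\qquad(s\in\mathbb Z).\tag{3}$$
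An element of $W^s(\mathbb R^n)$ that vanishes on $G$ is a limit of functions in $C_c^\infty(O')$: translate it into $O'$, mollify and cut off. Thus the zero extensions of $\mathcal D_{\Gamma_0}$ are dense in the right side of (3).

For $s\ge0$ the two norms agree. For $s<0$ they are obtained by testing against $\mathcal D_{\Gamma_0'}$ and $C_c^\infty(O)$, respectively, normed in $W^{-s,p'}$. Functions of the second class restrict to functions of the first. Conversely, extend $\varphi\in\mathcal D_{\Gamma_0'}$ by zero to $O'$, and then to $\mathbb R^n$ by Rychkov's operator. The result has comparable norm and vanishes on $G'$, so it lies in the closure of $C_c^\infty(O)$. This proves (3).

**Step 3: the estimate in a model.** Let $E$ be Rychkov's extension from $G$, restricted to $O$, with $E=0$ if $G=\emptyset$. For $u$ in the space (3), put
$$v=h_Ou,\qquad w=u-dv,\qquad v'=v-dEh_G(v|_G),\qquad Vu=v'-E(v'|_G).$$
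Then $Vu$ vanishes on $G$, and $V$ gains one derivative.

Write $[u]=\|du\|_{s-1}+\|u\|_{s-1}$. Step 1 gives $\|v\|_s+\|w\|_s\le C[u]$. On $G$ we have $dv=-w$, so Step 1 on $G$ gives
$$\|v'|_G\|_{s+1}\le C(\|w\|_s+\|v\|_s)\le C[u].$$
Since $u-dVu=w+dE(v'|_G)$, estimate (2) follows.

**Step 4: patching.** Take a finite partition of unity $\chi_i$ on $\overline\Omega$ subordinate to the charts. Take cutoffs $\tilde\chi_i$ in the same charts, equal to one on $\operatorname{supp}\chi_i$. Multiplication by these functions is bounded between the spaces of the pair and those of the model; for $s<0$ this follows by duality. Put $Vu=\sum_i\tilde\chi_iV_i(\chi_iu)$. Then
$$u-dVu=\sum_i\tilde\chi_i\big(\chi_iu-dV_i(\chi_iu)\big)-\sum_id\tilde\chi_i\wedge V_i(\chi_iu),$$
and both sums are bounded in $W^s_\Gamma$ by $C[u]$. ∎

## 3. Two algebraic lemmas

Let $R=\mathbb C[\xi_1,\dots,\xi_n]$ and $\mathfrak m=(\xi_1,\dots,\xi_n)$. Call an $R$-module $X$ *acyclic* if its Koszul complex
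$$0\to X\xrightarrow{\xi\wedge}X\otimes\Lambda^1\mathbb C^n\xrightarrow{\xi\wedge}\cdots\xrightarrow{\xi\wedge}X\otimes\Lambda^n\mathbb C^n\to0$$
is exact at every place. Equivalently, $\operatorname{Tor}^R_i(R/\mathfrak m,X)=0$ for all $i\ge0$. In particular, $\mathfrak mX=X$.

Call a finitely generated module $Q$ *free off the origin* if $Q_{\mathfrak n}$ is free for every maximal ideal $\mathfrak n\ne\mathfrak m$. The image and cokernel of a matrix of complex constant rank have this property, because over each such $R_{\mathfrak n}$ the matrix is equivalent to $\operatorname{diag}(I,0)$.

**Lemma 2.** *If $X$ is acyclic and $Q$ is free off the origin, then $\operatorname{Tor}_i(Q,X)=0$ for all $i\ge1$.*

*Proof.* A finitely generated module supported at $\mathfrak m$ has a finite filtration with quotients $R/\mathfrak m$. So all its Tor groups with $X$ vanish, including $\operatorname{Tor}_0$.

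Choose generators $\phi_1,\dots,\phi_l$ of $\operatorname{Hom}(Q,R)$, and let $\phi:Q\to R^l$ be the resulting map. At each $\mathfrak n\ne\mathfrak m$ it is split injective, because the $\phi_j$ generate the dual of the free module $Q_{\mathfrak n}$. Thus $\ker\phi$ is supported at $\mathfrak m$, and $Q'=\operatorname{coker}\phi$ is again free off the origin. For $i\ge1$,
$$\operatorname{Tor}_i(Q,X)\cong\operatorname{Tor}_i(\phi(Q),X)\cong\operatorname{Tor}_{i+1}(Q',X).$$
Repeat this $n$ times. By Hilbert's syzygy theorem, $\operatorname{Tor}_j$ vanishes for $j>n$. ∎

Let $\mathfrak a$ be the ideal generated by the minors $\mu_{IJ}$ of $A$.

**Lemma 3.** *Let $BA=0$ and $\operatorname{rank}B=M-r$ on $\mathbb C^n\setminus0$. Let $S$ be an $M\times K$ matrix whose columns generate the kernel of $B$ on $R^M$.*

1. *If $\mathfrak aX=X$, then $SX^K=AX^N$.*
2. *If $X$ is acyclic, then $SX^K$ is the kernel of $B$ on $X^M$.*

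*Proof.* The columns of $A$ lie in $SR^K$, so $AX^N\subset SX^K$. Conversely, let $f$ be a column of $S$ and let $\mu_{IJ}\ne0$. Over $\mathbb C(\xi)$, the columns $A_J$ form a basis of $\ker B$. Cramer's rule gives $\mu_{IJ}f=A_J\operatorname{adj}(A_{IJ})f_I$. Hence $S(\mathfrak aX)^K\subset AX^N$, which proves part 1.

The maps $S$ and $B$ begin a free resolution of $\operatorname{coker}B$. So the kernel of $B$ on $X^M$, modulo $SX^K$, is $\operatorname{Tor}_1(\operatorname{coker}B,X)$. This vanishes by Lemma 2. ∎

We will use two facts about $\mathfrak a$. If $A$ has complex constant rank, then $\mathfrak a$ contains a power of $\mathfrak m$ by the Nullstellensatz. Hence $\mathfrak aX=X$ for every acyclic $X$. If $A$ has real constant rank, then $\mathfrak a$ contains the homogeneous elliptic polynomial
$$\omega=\sum_{\mu_{IJ}\ne0}(\xi\cdot\xi)^{\ell-\deg\mu_{IJ}}\,\overline{\mu_{IJ}}\,\mu_{IJ},\tag{4}$$
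where $\ell$ is large and the bar conjugates coefficients.

## 4. Sufficiency

### Proof of Theorem B

**Part 1.** Let $X^s$ be the space of bounded operators $Y\to W_\Gamma^{s,p}$ modulo compact operators. Make $X=\bigoplus_{s\in\mathbb Z}X^s$ an $R$-module by letting $\xi_j$ act as $D_j:X^s\to X^{s-1}$.

This module is acyclic. Indeed, let $U$ be a bounded operator from $Y$ to $W_\Gamma^{s,p}$-forms such that $dU$ is compact into $W_\Gamma^{s-1,p}$. The operator $U$ is also compact into $W_\Gamma^{s-1,p}$. By (2), $U-dVU$ is compact into $W_\Gamma^{s,p}$. So every closed class is exact.

Next, $\mathfrak aX=X$. For complex constant rank this was noted above. For $\Gamma=\emptyset$ it holds because $\omega(D):W^{s+2\ell,p}(\Omega)\to W^{s,p}(\Omega)$ has a bounded right inverse. To construct one, extend to a compactly supported distribution, convolve with a fundamental solution and restrict to $\Omega$. Boundedness is interior elliptic regularity.

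The class of the inclusion $Y\to W_\Gamma^{b,p}$ is an element of $X^M$ killed by $B$. By Lemma 3 it lies in $AX^N$. Taking homogeneous components, we obtain a bounded $T_0:Y\to W_\Gamma^{a,p}$ such that $AT_0$ is the identity of $Y$ plus a compact operator.

Thus $AT_0:Y\to Y$ is Fredholm. Its range $Y_0$ is closed and has finite codimension, and $A$ has a bounded right inverse on $Y_0$. The range of $A$ lies between $Y_0$ and $Y$, so it is the sum of $Y_0$ and a finite-dimensional space. This proves part 1.

For the remaining parts we use the following theorem of Costabel and McIntosh [CM]. On a bounded Lipschitz domain, the inclusion of $C^\infty(\overline\Omega)$-forms into the complex $(W^{s-j,p}(\Omega;\Lambda^j),d)$ induces an isomorphism in cohomology for every $s$, and the dimensions of the cohomology spaces are the Betti numbers of $\Omega$.

From now on let $X=\bigoplus_sW^{s,p}(\Omega)$. As above, $\omega X=X$.

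**Part 2.** Let $\mathcal P\subset X$ consist of the polynomials in each summand. By the cited theorem and the polynomial Poincaré lemma, $\mathcal P\to X$ induces an isomorphism in Koszul cohomology. Hence $X/\mathcal P$ is acyclic. Lemma 3 gives $f=Au+\pi$ with $\pi$ polynomial, and then $B\pi=0$.

Suppose that the rows of $B$ generate all relations. Then $qA\mapsto(q(D)\pi)(0)$ is a well-defined linear functional on the graded submodule $R^{1\times M}A$ of $R^{1\times N}$, and it vanishes in high degrees. Extend it degree by degree, by zero in high degrees. The extension has the form $y\mapsto(y(D)\pi')(0)$ for a polynomial field $\pi'$. All derivatives of $A\pi'-\pi$ vanish at $0$, so $\pi=A\pi'$.

**Part 3.** Put $X'=\bigoplus_sW^{s-t,p}(\Omega)\supset X$. By the cited theorem, $X'/X$ is acyclic. The module $Q=\operatorname{coker}S\cong\operatorname{im}B$ is free off the origin, so $\operatorname{Tor}_1(Q,X'/X)=0$. Hence $Q\otimes X\to Q\otimes X'$ is injective. By Lemma 3(1), this is the map $X^M/AX^N\to X'^M/AX'^N$. Its injectivity gives the assertion. ∎

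### Proof of 1 ⇒ 2 in Theorem A

Assume (Mx), or assume (Fr) and $\Gamma=\emptyset$. Define
$$B(\xi)f=\alpha(\xi)\wedge f .\tag{5}$$
Then $BA=0$ at generic points, hence identically. The degree of a nonzero $\alpha_I$ is a constant minus $\sum_{i\in I}b_i$, so $B$ has type $(b,c)$ for some $c$. For $\zeta\ne0$, the $r$-vector $\alpha(\zeta)$ is nonzero. It is decomposable, being a limit of decomposable vectors. Therefore $\operatorname{rank}B(\zeta)=M-r$, and Theorem B applies.

The space $Y$ is complemented in $W_\Gamma^{b,p}$. This is trivial if $B=0$. Otherwise $B$ itself satisfies (Mx), so the preceding paragraph gives a right inverse $T_B$ on its range, and $I-T_BB$ projects onto $Y$.

The range of $A$ is closed and has finite codimension in $Y$, so it is complemented too. Let $T$ be a projection onto it, followed by the right inverse of $A$. Then $ATA=A$.

Finally, assume (Di) and $\Gamma=\partial\Omega$. The transpose $A^*(\xi)=A(-\xi)^{\mathsf T}$ has type $(-b,-a)$ and satisfies (Fr). Apply the free case to $A^*$ with exponent $p'$, and take adjoints. ∎

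The implication 2 ⇒ 3 is immediate.

## 5. Necessity

Let $\mathcal N(\Gamma')$ be the closure of the set of inner unit normals at those points of $\Gamma'$ where the boundary graph is differentiable. It is nonempty if $\Gamma'\ne\emptyset$.

**Lemma 4.** *Let $A,Q,A'$ have types $(a,b)$, $(a,c)$ and $(-c,b')$. Suppose that*
$$\Big|\int_\Omega Qu\cdot\varphi\Big|\le C\|Au\|_{W_\Gamma^{b,p}}\|A'\varphi\|_{W_{\Gamma'}^{b',p'}}$$
*for all fields $u$ with entries in $\mathcal D_\Gamma$ and $\varphi$ with entries in $C_c^\infty(\Omega)$. Then, for real unit vectors $\xi$ and all constant vectors $w,z$,*
$$|Q(\xi)w\cdot z|\le C|A(\xi)w|\,|A'(-\xi)z|.\tag{6}$$
*Moreover, there is $L$ with the following property. Let $\nu\in\mathcal N(\Gamma')$ and $\zeta=\xi+\tau\nu$, where $0\ne\xi\perp\nu$ is real and $\operatorname{Im}\tau>0$. For all $w$ and all vector-valued $\Phi\in C_c^\infty(0,\infty)$,*
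$$\Big|\int_0^\infty e^{i\tau t}Q(\zeta)w\cdot\Phi\,dt\Big|\le C(\xi,\tau)\,|A(\zeta)w|\,\|A'(-\xi+\nu D_t)\Phi\|_{W^{L,p'}(0,\infty)},\tag{7}$$
*with $C(\xi,\tau)$ locally bounded.*

*Proof.* Choose $m\ge0$ and $L$ so that all $b_i+m$ and $b_l'+m$ lie in $[0,L]$. For a unit vector $\theta$, replace $u,\varphi$ by $\partial_\theta^mu,\partial_\theta^m\varphi$. This gives
$$\Big|\int_\Omega\partial_\theta^{2m}Qu\cdot\varphi\Big|\le C\|Au\|_{b+m,p}\|A'\varphi\|_{b'+m,p'},$$
and all norms now have nonnegative order.

Let $x_0\in\Gamma'$ have inner normal $\nu$, and put $H=\{x\cdot\nu>0\}$. For $U\in C_c^\infty(\mathbb R^n)$ and $\Psi\in C_c^\infty(H)$, the fields
$$u_j(x)=\delta^{a_j+m-n/p}U_j\Big(\frac{x-x_0}\delta\Big),\qquad\varphi_i(x)=\delta^{-c_i+m-n/p'}\Psi_i\Big(\frac{x-x_0}\delta\Big)$$
are admissible for small $\delta$. The indicator function of $(\Omega-x_0)/\delta$ converges almost everywhere to that of $H$. Letting $\delta\to0$ gives
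$$\Big|\int_H\partial_\theta^{2m}QU\cdot\Psi\Big|\le C\|AU\|_{W^{L,p}(H)}\|A'\Psi\|_{W^{L,p'}(H)}.\tag{8}$$
The constant does not depend on $x_0$, so (8) holds for all $\nu\in\mathcal N(\Gamma')$ by continuity. Taking $x_0\in\Omega$ instead gives (8) with $H=\mathbb R^n$.

Write $x=y+t\nu$ with $y\perp\nu$, and fix a real $0\ne\eta\in C_c^\infty(\nu^\perp)$. In (8) take $\theta=\xi/|\xi|$ and
$$U=\varepsilon^{(n-1)/p}\eta(\varepsilon y)e^{i\xi\cdot y}e^{i\tau t}w,\qquad\Psi=\varepsilon^{(n-1)/p'}\eta(\varepsilon y)e^{-i\xi\cdot y}\Phi(t).$$
This $U$ is allowed, by cutting off in $t$, because it decays exponentially in $H$. As $\varepsilon\to0$, all terms containing derivatives of $\eta$ vanish, and we obtain (7). The same argument on $\mathbb R^n$, with the waves $e^{i\xi\cdot x}w$ and $e^{-i\xi\cdot x}z$ cut off in all variables, gives (6). ∎

**Lemma 5.** *Let $\Gamma\ne\emptyset$ and let $\omega$ be a homogeneous elliptic polynomial. If $y\in W_\Gamma^{s,p}$ and $\omega(D)y=0$, then $y=0$.*

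*Proof.* The map $\varphi\mapsto\langle y,\varphi|_\Omega\rangle$ is a distribution on $\mathbb R^n\setminus\overline{\Gamma'}$, supported in the connected set $\Omega\cup\Gamma$. It is annihilated by $\omega(D)$, so it is real analytic. The component containing $\Omega\cup\Gamma$ contains points outside $\overline\Omega$. Hence the distribution vanishes. Since $\mathcal D_{\Gamma'}$ is dense in the dual space, $y=0$. ∎

We also need a fact about generic lines.

**(G)** *Let $\nu$ be a real unit vector. A polynomial vector whose entries have no common factor has no zero on $\xi+\mathbb C\nu$, for a dense set of real $\xi\perp\nu$.*

Indeed, its zero set has complex dimension at most $n-2$. The projection of this set along $\nu$ therefore lies in a proper algebraic subset of $\mathbb C^{n-1}$.

### Proof of 3 ⇒ 1 in Theorem A

Assume (K) for some Lipschitz pair. If $Av=0$, then $\int Au\cdot\varphi=\langle u-v,A^*\varphi\rangle$. Hence
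$$\Big|\int_\Omega Au\cdot\varphi\Big|\le C\|Au\|_{W_\Gamma^{b,p}}\|A^*\varphi\|_{W_{\Gamma'}^{-a,p'}}\qquad(u\in\mathcal D_\Gamma^N,\ \varphi\in\mathcal D_{\Gamma'}^M).\tag{9}$$
So Lemma 4 applies with $Q=A$ and $A'=A^*$.

**Step 1: real constant rank** (compare [GuR]). Insert singular vectors of $A(\xi)$ into (6). Each singular value $\sigma$ satisfies $\sigma\le C\sigma^2$, so the nonzero singular values are bounded below on the unit sphere. The rank is therefore locally constant on the sphere, and hence constant. By homogeneity it equals $r$ on $\mathbb R^n\setminus0$.

**Step 2: $\alpha$ has no zero in $(\mathbb R^n+\mathbb C\nu)\setminus0$ for $\nu\in\mathcal N(\Gamma')$.** Suppose $\alpha(\zeta_0)=0$, where $0\neq\zeta_0=\xi_0+\tau_0\nu$ and $\xi_0\perp\nu$ is real. By Step 1 and homogeneity, $\xi_0\ne0$ and $\tau_0\notin\mathbb R$. Replacing $\zeta_0$ by $-\zeta_0$ if necessary, assume $\operatorname{Im}\tau_0>0$.

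The vector $\alpha(\xi_0+\tau\nu)$ is nonzero for real $\tau$. So we can write
$$\alpha(\xi_0+\tau\nu)=(\tau-\tau_0)^l\,\tilde\alpha(\tau),\qquad l\ge1,\quad\tilde\alpha(\tau_0)\ne0,$$
with $\tilde\alpha$ polynomial. Let $q(\tau)$ be the matrix of $f\mapsto\tilde\alpha(\tau)\wedge f$. Then $q(\tau)A(\xi_0+\tau\nu)=0$ identically.

Choose $\phi\in C_c^\infty(0,\infty)$ with $\int e^{i\tau_0t}\phi\,dt\ne0$, and let $\Phi$ run through the columns of $q(-D_t)^{\mathsf T}\phi$. Then $A(\xi_0-\nu D_t)^{\mathsf T}\Phi=0$, so the last norm in (7) is $O(|\xi-\xi_0|)$. Integrating by parts on the left of (7), we get
$$|\tilde\alpha(\tau)\wedge f|\le C|\xi-\xi_0|\,|f|\qquad\text{for }f\in\operatorname{im}A(\zeta).\tag{10}$$
This holds for all $\zeta=\xi+\tau\nu$ near $\zeta_0$ in $Z=\mathbb R^n+\mathbb C\nu$.

The points where $A$ has rank $r$ are dense in $Z$. Let $\zeta\to\zeta_0$ through such points. By (10), every limit of the $r$-planes $\operatorname{im}A(\zeta)$ is annihilated by $\tilde\alpha(\tau_0)\wedge$, and so has Plücker vector $\tilde\alpha(\tau_0)$. Thus $[\alpha(\zeta)]\to[\tilde\alpha(\tau_0)]$ in projective space. Choose $I$ with $\tilde\alpha_I(\tau_0)\ne0$. By density and continuity,
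$$|\alpha(\zeta)|\le C|\alpha_I(\zeta)|\qquad\text{for all }\zeta\in Z\text{ near }\zeta_0.\tag{11}$$

The function $\tau\mapsto\alpha_I(\xi_0+\tau\nu)$ has an isolated zero at $\tau_0$. By Rouché's theorem, for *every* real $\xi\perp\nu$ near $\xi_0$, the function $\alpha_I(\xi+\tau\nu)$ has a zero near $\tau_0$. By (11), the whole vector $\alpha$ vanishes there. This contradicts (G).

**Step 3: $\beta$ has no zero in $(\mathbb R^n+\mathbb C\nu)\setminus0$ for $\nu\in\mathcal N(\Gamma)$.** Inequality (9) is symmetric under $(A,\Gamma,p)\leftrightarrow(A^*,\Gamma',p')$. Apply Step 2 to $A^*$.

**Step 4: if $\Gamma$ and $\Gamma'$ are nonempty, then $g$ is constant.** Extend $\beta_J$ to be alternating in its indices. Let $P$ be the matrix with entries $P_{J',j}=\beta_{(J',j)}$, where $J'$ runs through the increasing $(r-1)$-tuples. It has type $(a,c)$ for some $c$, and it has two further properties.

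First, $\operatorname{rank}P(\zeta)\ge r$ whenever $\beta(\zeta)\ne0$. Indeed, the rows $J\setminus\{j\}$ for $j\in J$, together with the columns $J$, form a diagonal matrix with entries $\pm\beta_J(\zeta)$.

Second, expand the minor $g\alpha_I\beta_{(J',j)}$ along its last column. This shows that $g\alpha_IP=C_IA$ for a polynomial matrix $C_I$. Hence $\omega P=C'A$ for a polynomial matrix $C'$, with $\omega$ as in (4).

By Lemma 5, every $v\in W_\Gamma^{a,p}$ with $Av=0$ therefore satisfies $Pv=0$. Now (K) gives $\|Pu\|_{c,p}\le C\|Au\|_{b,p}$. Apply Lemma 4 with $Q=P$ and $A'=I$, and fix $\nu\in\mathcal N(\Gamma')$. From (7),
$$\ker A(\xi+\tau\nu)\subset\ker P(\xi+\tau\nu)\qquad(0\ne\xi\perp\nu,\ \operatorname{Im}\tau>0).\tag{12}$$

Suppose $g$ is not constant. By (G), choose a real $0\ne\xi\perp\nu$ such that $\beta$ has no zero on $\xi+\mathbb C\nu$. Since $g(\nu)\ne0$, the polynomial $g$ has a zero $\zeta=\xi+\tau\nu$ on this line. By Step 1, $\tau$ is not real, and after replacing $\zeta$ by $-\zeta$ we may assume $\operatorname{Im}\tau>0$. Then $\operatorname{rank}A(\zeta)<r\le\operatorname{rank}P(\zeta)$, contradicting (12).

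**Conclusion.** A nonreal $\zeta$ lies in $\mathbb R^n+\mathbb C\nu$ for both choices $\nu=\pm\operatorname{Im}\zeta/|\operatorname{Im}\zeta|$. On a bounded $C^1$ domain, every unit vector is an inner normal. So Steps 1–3 give (Fr) in the free case and (Di) in the Dirichlet case.

For the ball with a hemisphere, each of $\mathcal N(\Gamma)$ and $\mathcal N(\Gamma')$ contains one of $\pm\nu$. So Steps 1–4 give (Mx). Step 4 also proves the last assertion of Theorem A. ∎

## 6. Proof of Theorem C

**Part 1.** When $n=2$, the zero set of $\alpha$ is a cone of dimension at most zero. So real constant rank implies (Fr).

The assertions for $1<p<\infty$ follow from Theorem A and Theorem B(3), with $B$ as in (5). For $p=\infty$, use them with an exponent $q>n$ and the embedding $W^{k,q}\subset W^{k-1,\infty}$. For $p=1$, use (K) with weights $(k-1,-1)$ and an exponent $1<q<n/(n-1)$, together with $L^1\subset W^{-1,q}$.

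**Part 2.** Write $z=x_1+ix_2$, $t=x_3$ and $y=(x_4,\dots,x_n)$. Put $m=n+2k+3$. For $u=(u_1,\dots,u_m)$ set $u_{m+1}=0$, and define
$$A_1u=\big(\partial_{\bar z}u_l,\ \nabla_yu_l,\ \partial_tu_l-\partial_zu_{l+1}\big)_{l=1}^m,\qquad A=\nabla^{k-1}A_1 .$$
The symbol is injective for real $\xi\ne0$. The first two groups of equations show this unless $\xi$ is parallel to $e_3$, and in that case the third group does. Separating real and imaginary parts gives a real elliptic operator.

We have the telescoping identity
$$\partial_t^mu_1=\sum_{l=1}^m\partial_t^{m-l}\partial_z^{l-1}(\partial_tu_l-\partial_zu_{l+1}).$$
Since $m\ge k$, every distribution $\pi$ with $A\pi=0$ satisfies $\partial_t^m\pi_1=0$.

For large integers $\lambda$ put
$$u_l^\lambda=\frac{t^{m+1-l}}{(m+1-l)!}\,\partial_z^{m-l}z^\lambda .$$
The only nonzero component of $A_1u^\lambda$ is $\partial_tu_m^\lambda=z^\lambda$. Hence $\|Au^\lambda\|_{L^\infty(\mathbb B)}\le C\lambda^{k-1}$.

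Fix $j$, let $A\pi=0$, and put $w=\partial_z^j(u_1^\lambda-\pi_1)$. Then
$$\partial_t^mw=c_\lambda z^{\lambda-j-m+1},\qquad c_\lambda\ge c\lambda^{j+m-1}.$$
Take $\rho\in C_c^\infty(\mathbb B)$ with $\int\rho=1$, and test this equation against
$$\psi=z^{-(\lambda-j-m+1)}\,\rho\big(\lambda(z-1)+2,\ \sqrt\lambda\,t,\ \sqrt\lambda\,y\big).$$
On the support of $\psi$ we have $1-3/\lambda<|z|<1-1/\lambda$ and $t^2+|y|^2<1/\lambda$. So $\psi\in C_c^\infty(\mathbb B)$ and $|\partial_t^m\psi|\le C\lambda^{m/2}$. Therefore
$$c_\lambda\lambda^{-(n+2)/2}=|\langle w,\partial_t^m\psi\rangle|\le C\lambda^{m/2}\|w\|_{L^1(\mathbb B)}.$$
By the choice of $m$, this gives $\|w\|_{L^1}\ge c\lambda^{j+k-1/2}$. The quotient in the theorem is thus at least $c\lambda^{j+1/2}$. ∎

## 7. Proof of Theorem D

Put $n'=n/(n-1)$. A homogeneous operator $L$ of order $l$ is *cocanceling* if $\bigcap_{\xi\in\mathbb R^n\setminus0}\ker L(\xi)=0$. For such $L$, the strong Bourgain–Brezis estimate of Van Schaftingen [VS, Theorem 9.2] states that
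$$\|f\|_{\dot W^{-1,n'}(\mathbb R^n)}\le C\big(\|f\|_{L^1}+\|Lf\|_{\dot W^{-1-l,n'}(\mathbb R^n)}\big)\qquad(f\in C_c^\infty).\tag{13}$$
We first transfer it to Lipschitz pairs.

**Lemma 6.** *Let $L$ be cocanceling of order $l\ge1$. Let $f$ and $F$ have entries in $\mathcal D_\Gamma$, with $L(f-\operatorname{div}F)=0$. Then*
$$\|f\|_{W_\Gamma^{-1,n'}}\le C\big(\|f\|_{L^1(\Omega)}+\|F\|_{L^{n'}(\Omega)}\big).$$

*Proof.* **Local estimate.** Suppose that $f,F$ are smooth and satisfy the equation on the double $2U$ of a ball $U$. We claim that
$$\Big|\int f\cdot\varphi\Big|\le C\big(\|f\|_{L^1(2U)}+\|F\|_{L^{n'}(2U)}\big)\|\nabla\varphi\|_{L^n}\qquad(\varphi\in W_0^{1,n}(U)).\tag{14}$$
By scaling, take $U=\mathbb B$. Choose $\chi\in C_c^\infty(2U)$ equal to one on $U$, and $\rho\in C_c^\infty(2U\setminus\overline U)$ with integral one. Put $f_1=\chi f-\rho\int\chi f$.

Let $\psi$ be a test function with $\|\nabla^{l+1}\psi\|_{L^n}\le1$. Since $\int f_1=0$, subtracting a polynomial of degree at most $l$ from $\psi$ does not change $\int f_1\cdot L^*\psi$. We may therefore assume that $\psi$ is bounded in $W^{l+1,n}(2U)$, and hence in $W^{l-1,\infty}(2U)$. Now
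$$\int f_1\cdot L^*\psi=\int\operatorname{div}F\cdot L^*(\chi\psi)+\int f\cdot[\chi,L^*]\psi-\Big(\int\chi f\Big)\cdot\int\rho L^*\psi .$$
The commutator has order $l-1$. After one integration by parts in the first term, the right side is bounded by $C(\|f\|_{L^1(2U)}+\|F\|_{L^{n'}(2U)})$. Applying (13) to $f_1$ proves (14).

**Summation.** Put $\delta=\min(1,\operatorname{dist}(\cdot,\overline{\Gamma'}))$. Each $\varphi\in\mathcal D_{\Gamma'}$ has an extension $\tilde\varphi$ to $\mathbb R^n$ with
$$\|\nabla\tilde\varphi\|_{L^n}+\|\tilde\varphi/\delta\|_{L^n}\le C\|\varphi\|_{W^{1,n}(\Omega)}.\tag{15}$$
Indeed, Step 2 of Lemma 1 extends each $\chi_i\varphi$ to an element of $W_0^{1,n}(O_i)$, where $O_i$ does not meet $\overline{\Gamma'}$ within the chart. Apply Hardy's inequality when $O_i$ is an epigraph, multiply by $\tilde\chi_i$, and sum.

Extended by zero, $f$ and $F$ are smooth on $\mathbb R^n\setminus\overline{\Gamma'}$ and satisfy the equation there. Take a Whitney cover of this set by balls $U_i$ of radius comparable to $\delta$, whose doubles lie in the set and have bounded overlap. Let $\eta_i$ be a subordinate partition of unity with $|\nabla\eta_i|\le C/\delta$. By (15),
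$$\sum_i\|\nabla(\eta_i\tilde\varphi)\|_{L^n}^n\le C\|\varphi\|_{W^{1,n}(\Omega)}^n .$$
Apply (14) to each $\eta_i\tilde\varphi$, and sum using Hölder's inequality. This proves the lemma. ∎

To prove the theorem we use the algebraic splitting of [GLN, GLV]. Write $u=u_0+u_1$, where $u_0$ is the pointwise orthogonal projection onto $\ker\Pi$. Then $\|u_1\|_{W^{k-1,q}}\le C\|\Pi u\|_{W^{k-1,q}}$. Theorem A for $A_0$, with weights $(k-1,-1)$, gives
$$\operatorname{dist}_{W^{k-1,q}}(u_0,\mathcal K)\le C\|Au-Au_1\|_{W_\Gamma^{-1,q}}.$$
This proves (1). For $1<p<n$, the Sobolev embedding gives $L^p\subset W_\Gamma^{-1,q}$.

For $p=1$, let $L$ be the operator (5) associated with $A_0$. It is homogeneous, and $\ker L(\xi)=\operatorname{im}A_0(\xi)$ for real $\xi\ne0$. Since $A_0$ is nonzero and canceling, $L$ is cocanceling of positive order. Write $Au_1=\operatorname{div}F$, with $F$ a constant linear function of $\nabla^{k-1}u_1$. Then $L(Au-\operatorname{div}F)=LA_0u_0=0$. By Lemma 6,
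$$\|Au\|_{W_\Gamma^{-1,n'}}\le C\big(\|Au\|_{L^1}+\|\Pi u\|_{W^{k-1,n'}}\big).$$
Inserting this in (1) gives the endpoint inequality.

Finally, let $A_0$ be $\mathbb C$-elliptic. It satisfies (Mx), hence also (Fr) and (Di), and it is canceling by [GmR]. If $A_0v=0$, multiplication by adjugate matrices shows that every maximal minor of $A_0$ annihilates $v$. Thus $\omega(D)v=0$, and Lemma 5 gives $v=0$ when $\Gamma\ne\emptyset$. ∎
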